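\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\xx}{\mathbf{x}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Large representations]{Hyperbolicity cones of matching polynomials have no small spectrahedral representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give explicit hyperbolic polynomials in $n$ variables, of degree less than $n$, whose hyperbolicity cones have smallest spectrahedral representations of size $\exp(\Theta(n^{1/3}))$. As a consequence, the cone of the matching polynomial of $K_{n,n}$ needs matrices of size $\exp(\Omega(n^{1/3}))$. A superpolynomial bound was previously known under the hypothesis $\mathrm{VP}\neq\mathrm{VNP}$. The proof degenerates an arbitrary representation to a Laplacian-type pencil on a path and then uses entropy.
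\end{abstract}

\maketitle

\section{Introduction and main results}

Let $h$ be a real form in $n$ variables, and let $\ee\in\RR^n$ satisfy $h(\ee)\neq0$. One calls $h$ \emph{hyperbolic} with respect to $\ee$ if $t\mapsto h(t\ee-\xx)$ is real-rooted for each $\xx\in\RR^n$. If $\lambda_h(\xx)$ denotes the least root, then the \emph{hyperbolicity cone} is
$$
\Lambda_+(h,\ee)=\{\xx\in\RR^n:\lambda_h(\xx)\geq0\}.
$$
G\aa rding \cite{Ga} showed that this cone is convex, that its interior is the component of $\{h\neq0\}$ containing $\ee$, and that any interior point may take the place of $\ee$.

A \emph{pencil} of size $N$ is a linear map $L$ from $\RR^n$ to the real symmetric $N\times N$ matrices. It \emph{represents} the cone $\{\xx:L(\xx)\succeq0\}$, and cones which arise in this way are called \emph{spectrahedral}. We write $\size(C)$ for the least size of a pencil representing $C$.

The generalized Lax conjecture asserted that all hyperbolicity cones are spectrahedral. A counterexample was recently given in \cite{OAI}, but the conclusion holds for many important families. Br\"and\'en \cite{Br} proved it for elementary symmetric polynomials, and Amini \cite{Am} carried his method over to the \emph{matching polynomials}
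$$
\mu_G(\xx,\ww)=\sum_{M}(-1)^{|M|}\prod_{e\in M}w_e^2\prod_{v\notin V(M)}x_v .
$$
Here $M$ runs over the matchings of a graph $G$, and $\mu_G$ is hyperbolic with respect to $\ee=(\one,\mathbf 0)$. For further families see \cite{Ku2,KN,Sra}. The pencils of Br\"and\'en and Amini are exponentially large, which leads to the following problem, see \cite{Ol,RRSW}.

\begin{problem}\label{prob}
Find an explicit family of hyperbolic polynomials whose cones are spectrahedral, but have size superpolynomial in the degree and the number of variables. In particular, do the matching polynomials form such a family?
\end{problem}

The closest earlier results that we know of are these:
\begin{enumerate}
\item Kummer \cite{Ku1} proved a linear lower bound for Lorentz cones.
\item Raghavendra, Ryder, Srivastava and Weitz \cite{RRSW} showed that some hyperbolicity cones of degree $d$ in $n$ variables need size $(n/d)^{\Omega(d)}$. Their proof is by counting and does not identify such a cone.
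\item Oliveira \cite{Ol} proved a superpolynomial bound for matching polynomials, assuming that $\mathrm{VP}\neq\mathrm{VNP}$.
\item Netzer and Thom \cite{NT} used Clifford algebras to study pencils whose determinant is a power of a given quadratic. Such pencils may have to be exponentially large, but the cones themselves have linear size.
\end{enumerate}
By approximating the counterexample of \cite{OAI} with the cones of \cite{KN}, one also sees that the size of a spectrahedral hyperbolicity cone is not bounded by any function of $n$ and $d$. This compactness argument gives no estimate for a prescribed cone.

In this note we solve Problem \ref{prob}. For $m\geq2$ and $\ell\geq1$ take scalar variables $x_0,\ldots,x_\ell$ and vector variables $w_1,\ldots,w_\ell\in\RR^m$. With $|\cdot|$ the Euclidean norm, put
$$
J(\xx,\ww)=\begin{pmatrix}
x_0&-|w_1|&&\\
-|w_1|&x_1&\ddots&\\
&\ddots&\ddots&-|w_\ell|\\
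&&-|w_\ell|&x_\ell
\end{pmatrix},\qquad h_{m,\ell}=\det J .
$$
Then $h_{m,\ell}$ is the matching polynomial of a path of length $\ell$ in which each edge has multiplicity $m$. It has degree $\ell+1$ and $(m+1)\ell+1$ variables. Since $J$ is symmetric, $h_{m,\ell}$ is hyperbolic with respect to $\ee=(\one,\mathbf 0)$, and its hyperbolicity cone is
$$
C_{m,\ell}=\{(\xx,\ww):J(\xx,\ww)\succeq0\}.
$$

\begin{theorem}\label{main}
The cone $C_{m,\ell}$ is spectrahedral, and
$$
\exp\left(\frac{\min\{m,\sqrt{\ell}\}}{400}\right)\leq\size(C_{m,\ell})\leq\min\{2m^\ell,\,(\ell+1)2^m\}.
$$
In particular $C_{m,m^2}$, which has dimension $n=m^3+m^2+1$, has size $\exp(\Theta(n^{1/3}))$.
\end{theorem}

The polynomial $h_{m,\ell}$ can be evaluated in $O(m\ell)$ arithmetic operations, so the lower bound cannot be explained by computational hardness as in \cite{Ol}. Moreover $C_{m,\ell}$ is a linear image of a product of $\ell$ Lorentz cones, because a positive semidefinite tridiagonal matrix is a sum of positive semidefinite $2\times2$ blocks. Thus auxiliary variables reduce the size to $O(m\ell)$.

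One of our upper bounds uses a tree of words, as in the construction of \cite{Br}, which has a precursor in \cite[Section 9.1]{COSW}. There the polynomial of interest is made a factor of a minor of a weighted Laplacian. The underlying series--parallel graph is built from copies of $K_{2,m}$, and it is large because its vertices are words which record all the choices made on the way from the root. Similar pieces appear, joined in series, in Corollary \ref{match}. For the lower bound we prove that \emph{every} pencil for $C_{m,\ell}$ degenerates to a Laplacian-type pencil on a path, with a vector space at each vertex. At each step this pencil must either record information about $w_k$, as the words do, or come close to satisfying the Clifford relations. Both alternatives force the size to be large.

The entropy part of the proof also has precedents. Accumulating entropy one step at a time to bound a dimension is due to Nayak \cite{Na}, and Regev \cite{Re} used entropy for embeddings of series--parallel graphs. Dimension bounds for approximately anticommuting matrices were proved in \cite{OV,RV,Sl}. Lemma \ref{clifford} is a result of that kind, and one step in it follows Ball's spectral argument for reversible Markov chains \cite{Ba}.

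We now pass to simple graphs, and remove the hypothesis from Oliveira's theorem. Let $G_{m,\ell}$ consist of $\ell$ copies of $K_{2,m}$ in series. It has vertices $v_0,\ldots,v_\ell$ and $u_{kj}$, and edges $v_{k-1}u_{kj}$ and $u_{kj}v_k$, where $1\leq k\leq\ell$ and $1\leq j\leq m$.

We shall use a standard normalization. If $L$ represents $\Lambda_+(h,\ee)$, then $\ker L(\ee)$ lies in the kernel of each $L(\xx)$, since $\ee$ is an interior point. Removing this kernel and changing basis, we may assume that $L(\ee)=I$. The least eigenvalue of $L(\xx)$ is then $\lambda_h(\xx)$.

\begin{corollary}\label{match}
If $G$ has $G_{m,\ell}$ as a subgraph, then $\size(\Lambda_+(\mu_G,\ee))\geq\size(C_{m,\ell})$. In particular, for $n\geq8$, every pencil representing the hyperbolicity cone of the matching polynomial of $K_{n,n}$, or of $K_{2n}$, has size at least $\exp(\lfloor n^{1/3}\rfloor/400)$.
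\end{corollary}

\begin{proof}
For $\tau>0$ put $T_k=\tau x_k$, and let $\phi_\tau$ be the linear substitution which gives the vertices and edges of $G_{m,\ell}$ the values
\begin{gather*}
v_0\mapsto x_0,\qquad v_k\mapsto x_k+mT_k,\qquad u_{kj}\mapsto T_k,\\
v_{k-1}u_{kj}\mapsto w_{kj},\qquad u_{kj}v_k\mapsto T_k\qquad(k\geq1).
\end{gather*}
The other vertices of $G$, say $a$ in number, get the value $x_0$, and the other edges get $0$.

On the segment from $(\one,\mathbf 0)$ to $\phi_\tau(\ee)$ the edges with non-zero values form a forest of stars. There $\mu_G$ is the determinant of the symmetric matrix with the vertex values on the diagonal and the negated edge values off it. This matrix is positive definite at both ends of the segment, so $\phi_\tau(\ee)$ is interior to the cone of $\mu_G$. Hence $g_\tau=\tau^{-m\ell}\mu_G\circ\phi_\tau$ is hyperbolic with respect to $\ee$, and its cone is the preimage of the cone of $\mu_G$.

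A matching contains at most one edge $v_{k-1}u_{kj}$ for each $k$. Once these edges are chosen, the star with center $v_k$ and leaves $u_{k1},\ldots,u_{km}$ has lost nothing, one leaf, its center, or its center and one leaf. The matching polynomial of what remains is, respectively,
$$
T_k^m x_k,\qquad T_k^{m-1}(x_k+T_k),\qquad T_k^m,\qquad T_k^{m-1}.
$$
After division by $\tau^m$ these tend to $x_k^{m+1}$, $x_k^m$, $x_k^m$ and $0$ as $\tau\to\infty$. Therefore
$$
g_\tau\to g=x_0^a(x_1\cdots x_\ell)^m h_{m,\ell}.
$$
Since each $x_k$ is non-negative on $C_{m,\ell}$, we have $\Lambda_+(g,\ee)=C_{m,\ell}$.

A pencil of size $N$ for the cone of $\mu_G$ gives pencils $L_\tau$ of size at most $N$ for $\Lambda_+(g_\tau,\ee)$, with $L_\tau(\ee)=I$. At a point $p$ the extreme eigenvalues of $L_\tau(p)$ are $\lambda_{g_\tau}(p)$ and $-\lambda_{g_\tau}(-p)$, and these converge by continuity of roots. So a subsequence of the $L_\tau$ has constant size and converges. The limit has least eigenvalue $\lambda_g(p)$ at each $p$, and hence it represents $C_{m,\ell}$.

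Finally, $G_{m,m^2}$ is bipartite with parts of sizes $m^2+1$ and $m^3$. It is thus a subgraph of $K_{n,n}$ when $m=\lfloor n^{1/3}\rfloor\geq2$.
\end{proof}

The elementary symmetric polynomials arise by differentiating a product of variables repeatedly in the direction $\one$. We do not know whether their cones have polynomial size. If the direction is allowed to vary, the answer is negative. Let $D_\vv$ denote the derivative in the direction $\vv$.

\begin{corollary}
Let $m\geq2$, $r=m^3$ and $n=m^3+m^2+1$. There are explicit vectors $\vv_1,\ldots,\vv_r\in\{0,1\}^n$, each with three non-zero entries, such that the hyperbolicity cone of $D_{\vv_1}\cdots D_{\vv_r}(x_1\cdots x_n)$ with respect to $\one$ has size $\exp(\Theta(n^{1/3}))$.
\end{corollary}

\begin{proof}
Put $\ell=m^2$, name the variables $y_0,\ldots,y_\ell$ and $w_{kj}$, and write $\partial_k=\partial/\partial y_k$. Applying the $m\ell$ operators $\partial/\partial w_{kj}+\partial_{k-1}+\partial_k$ to the product of all the variables gives
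$$
f=\prod_{k=1}^\ell\prod_{j=1}^m\bigl(1+w_{kj}(\partial_{k-1}+\partial_k)\bigr)\,y_0\cdots y_\ell .
$$
Let $s_k=\sum_jw_{kj}$ and $s_0=s_{\ell+1}=0$. On polynomials which are affine in each $y_i$, the inner product acts as
$$
(1+s_k\partial_{k-1})(1+s_k\partial_k)(1-|w_k|^2\partial_{k-1}\partial_k),
$$
and $1+s\partial_k$ translates $y_k$ by $s$. Hence $f=h_{m,\ell}(\xx,\ww)$ with $x_k=y_k+s_k+s_{k+1}$. This change of variables is invertible. It takes $\one$ to a point where $J$ is strictly diagonally dominant, and so positive definite. Now apply Theorem \ref{main}.
\end{proof}

\section{Proof of Theorem \ref{main}}

We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Frobenius norms. Logarithms are natural.

A \emph{chain} consists of Euclidean spaces $V_0,\ldots,V_\ell$ and linear maps $B_k:\RR^m\to\Hom(V_{k-1},V_k)$, $1\leq k\leq\ell$, with the following properties.
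\begin{itemize}
\item[(A)] $\|B_k(w)\|\leq|w|$ for all $k$ and all $w\in\RR^m$.
\item[(B)] For all unit vectors $\omega_1,\ldots,\omega_\ell\in\RR^m$ there are unit vectors $\psi_k\in V_k$ such that $\psi_k=B_k(\omega_k)\psi_{k-1}$ for $1\leq k\leq\ell$.
\end{itemize}
The \emph{size} of the chain is $\sum_k\dim V_k$. To the maps $B_k$ we attach the pencil on $V_0\oplus\cdots\oplus V_\ell$ with quadratic form
\begin{equation}\label{lap}
Q_{\xx,\ww}(\psi)=\sum_{k=0}^\ell x_k|\psi_k|^2-2\sum_{k=1}^\ell\langle\psi_k,B_k(w_k)\psi_{k-1}\rangle .
\end{equation}

\begin{lemma}\label{normal}
The pencil \eqref{lap} of a chain represents $C_{m,\ell}$. Conversely, if $C_{m,\ell}$ is represented by a pencil of size $N$, then there is a chain of size at most $N$.
\end{lemma}

\begin{proof}
Consider a chain, and put $r_k=|\psi_k|$. By (A) we have $Q_{\xx,\ww}(\psi)\geq r^TJ(\xx,\ww)r$. For each $r$ with non-negative entries, equality is attained by rescaling the vectors given by (B), where $w_k=|w_k|\omega_k$. The off-diagonal entries of $J$ are non-positive, so $J\succeq0$ if and only if $r^TJr\geq0$ for all such $r$. This proves the first assertion.

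Now let
$$
L(\xx,\ww)=\sum_{k=0}^\ell x_kA_k-\sum_{k=1}^\ell F_k(w_k)
$$
represent $C_{m,\ell}$, where each $F_k$ is linear. We may assume that $\sum_kA_k=I$. The coordinate vectors of the $x_k$ lie in the cone, so $A_k\succeq0$. For $s>0$ and $|w|\leq1$ the cone also contains the points with $x_{k-1}=s$, $x_k=1/s$, $w_k=\pm w$ and all other coordinates zero. Thus
\begin{equation}\label{dom}
\pm F_k(w)\preceq sA_{k-1}+s^{-1}A_k .
\end{equation}

Let $U_k=\bigcap_{j>k}\ker A_j$, so that $0=U_{-1}\subseteq U_0\subseteq\cdots\subseteq U_\ell=\RR^N$. Let $V_k$ be the orthogonal complement of $U_{k-1}$ in $U_k$, and write matrices in blocks according to $\RR^N=V_0\oplus\cdots\oplus V_\ell$. We make three observations.
\begin{itemize}
\item[(a)] The $(i,j)$ block of $A_k$ is zero unless $i,j\geq k$, and the $(k,k)$ block is positive definite. Indeed, $U_k\cap\ker A_k=U_{k-1}$.
\item[(b)] The $(i,j)$ block of $F_k(w)$ is zero unless $i,j\geq k-1$. Indeed, the sum of the two positive semidefinite matrices $A_{k-1}+A_k\pm F_k(w)$ annihilates $U_{k-2}$, and hence so does each of them.
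\item[(c)] The $(k-1,k-1)$ block of $F_k(w)$ is zero. To see this, restrict \eqref{dom} to $V_{k-1}\subseteq\ker A_k$ and let $s\to0$.
\end{itemize}

For $\tau>0$ the substitution $x_k\mapsto\tau^{2k}x_k$, $w_k\mapsto\tau^{2k-1}w_k$ changes $J$ by a diagonal congruence, and so maps $C_{m,\ell}$ onto itself. Apply it to $L$, and then multiply the $i$th block row and the $i$th block column by $\tau^{-i}$, for each $i$. The resulting pencil $L_\tau$ still represents $C_{m,\ell}$. In it the $(i,j)$ blocks of $A_k$ and $F_k$ have been multiplied by $\tau^{2k-i-j}$ and $\tau^{2k-1-i-j}$, respectively. By (a)--(c), $L_\tau$ converges as $\tau\to\infty$. Only the $(k,k)$ block of $A_k$ and the $(k-1,k)$ and $(k,k-1)$ blocks of $F_k$ survive. If we give $V_k$ the inner product defined by $A_k$, then the limit has the form \eqref{lap} for some linear maps $B_k$.

Each $L_\tau$ is positive semidefinite on $C_{m,\ell}$ and singular on its boundary, and the limit inherits both properties. Positivity at the points used in \eqref{dom}, with $s=1$, gives (A). For (B) take $\xx=(1,2,\ldots,2,1)$ and $w_k=\omega_k$. Then $J$ is the Laplacian of a path, so this is a boundary point. Hence there is a $\psi\neq0$ with
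$$
0=Q_{\xx,\ww}(\psi)=\sum_{k=1}^\ell|\psi_k-B_k(\omega_k)\psi_{k-1}|^2+\sum_{k=1}^\ell\bigl(|\psi_{k-1}|^2-|B_k(\omega_k)\psi_{k-1}|^2\bigr).
$$
All summands are non-negative by (A), so all are zero. Thus $\psi_k=B_k(\omega_k)\psi_{k-1}$, and the $\psi_k$ have a common non-zero length.
\end{proof}

\begin{example}\label{words}
Let $V_k=(\RR^m)^{\otimes k}$ and $B_k(w)\psi=\psi\otimes w$. This is a chain of size $1+m+\cdots+m^\ell\leq2m^\ell$. Its pencil is supported on the tree of words of length at most $\ell$, as in \cite{Am,Br}. Eliminating the words from the longest to the shortest gives the recursion
$$
q_\ell=x_\ell,\qquad q_{k-1}=x_{k-1}-|w_k|^2/q_k .
$$
The determinant of the pencil is $\prod_kq_k^{m^k}$, while $h_{m,\ell}=\prod_kq_k$.
\end{example}

\begin{example}\label{exterior}
Let each $V_k$ be the exterior algebra of $\RR^m$, and let $B_k(w)$ be the sum of the map $\psi\mapsto w\wedge\psi$ and its adjoint. Then $B_k(w)$ is symmetric and $B_k(w)^2=|w|^2I$. This is a chain of size $(\ell+1)2^m$.
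\end{example}

The plan is to show that a small chain has a step which records almost no information (Lemma \ref{quiet}), and that such a step needs a large space, as in Example \ref{exterior} (Lemma \ref{clifford}). We first recall the facts about entropy that are needed, see \cite[Chapter 5]{Wa}.

A \emph{state} on a Euclidean space $W$ is a positive semidefinite operator $\rho$ of trace one. Its entropy $H(\rho)=-\tr\rho\log\rho$ lies between $0$ and $\log\dim W$. The \emph{relative entropy} of two states is $D(\rho\|\sigma)=\tr\rho(\log\rho-\log\sigma)$.
\begin{itemize}
\item[(E1)] $D$ is jointly convex in $(\rho,\sigma)$.
\item[(E2)] $D$ does not increase when a map $X\mapsto\sum_iK_iXK_i^T$ with $\sum_iK_i^TK_i=I$ is applied to both arguments \cite{Li}. The matrices $K_i$ may be rectangular.
\item[(E3)] $D(\rho\|\sigma)\geq\frac12\|\rho-\sigma\|_1^2$ (Pinsker's inequality).
\item[(E4)] $D(\rho\|\sigma)\geq\|\rho^{1/2}-\sigma^{1/2}\|_2^2$.
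\end{itemize}
For (E4), sum the inequality $a\log(a/b)-a+b\geq(\sqrt a-\sqrt b)^2$ over all eigenvalues $a$ of $\rho$ and $b$ of $\sigma$, weighted by the squared inner products of the eigenvectors.

If $\sigma_\omega$ is a state depending on a point $\omega$ of a finite probability space, and $\sigma=\EE\,\sigma_\omega$, we put
\begin{equation}\label{chi}
\chi(\sigma_\omega)=H(\sigma)-\EE\,H(\sigma_\omega)=\EE\,D(\sigma_\omega\|\sigma).
\end{equation}
From now on $\omega$ is uniformly distributed on
$$
\Omega=\{(\delta_i\pm\delta_j)/\sqrt2:1\leq i<j\leq m\},
$$
where $\delta_1,\ldots,\delta_m$ is the standard basis of $\RR^m$. An \emph{$\varepsilon$-system} on $W$ is a linear map $w\mapsto\Gamma_w$ from $\RR^m$ to the symmetric operators on $W$, together with states $\sigma_\omega$, $\omega\in\Omega$, such that
$$
\|\Gamma_w\|\leq|w|,\qquad\Gamma_\omega\sigma_\omega=\sigma_\omega\Gamma_\omega,\qquad\Gamma_\omega^2\sigma_\omega=\sigma_\omega,\qquad\chi(\sigma_\omega)\leq\varepsilon .
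$$

\begin{lemma}\label{quiet}
If there is a chain of size $N$, then there is an $\varepsilon$-system on a space $W$ with $2\leq\dim W\leq N$ and $\varepsilon=(\log N)/\ell$.
\end{lemma}

\begin{proof}
Let $\omega_1,\ldots,\omega_\ell$ be independent and uniform on $\Omega$. For each outcome choose vectors $\psi_0,\ldots,\psi_\ell$ as in (B). Note that each $\psi_k$ may depend on all the $\omega_j$. For $A\subseteq\{1,\ldots,\ell\}$ write $\omega_A=(\omega_j)_{j\in A}$, and let
$$
\rho^k_A=\EE[\psi_k\psi_k^T\mid\omega_A],\qquad H_k(A)=\EE\,H(\rho^k_A)\in[0,\log N].
$$

The operator $B=B_k(\omega_k)$ is a contraction and $|B\psi_{k-1}|=|\psi_{k-1}|$. So $\psi_{k-1}$ lies in $\ker(I-B^TB)$, on which $B$ is an isometry. If $k\in A$, then $B$ is determined by $\omega_A$, and we obtain
\begin{equation}\label{iso}
B^TB\rho_A^{k-1}=\rho_A^{k-1},\qquad\rho_A^k=B\rho_A^{k-1}B^T,\qquad H_k(A)=H_{k-1}(A).
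\end{equation}

If $j\notin A$, then by independence the pair $(\rho^k_{\{j\}},\rho^k_\emptyset)$ is the average over $\omega_A$ of the pair $(\rho^k_{A\cup\{j\}},\rho^k_A)$. Thus (E1) and \eqref{chi} give
\begin{equation}\label{cond}
H_k(\emptyset)-H_k(\{j\})\leq H_k(A)-H_k(A\cup\{j\}).
\end{equation}

Put $a_k=H_k(\{k+1,\ldots,\ell\})$ and $b_k=H_k(\{1,\ldots,k\})$. By \eqref{cond} and \eqref{iso},
\begin{align*}
H_k(\emptyset)-H_k(\{k\})&\leq a_k-H_k(\{k,\ldots,\ell\})=a_k-a_{k-1},\\
H_{k-1}(\emptyset)-H_{k-1}(\{k\})&\leq b_{k-1}-H_{k-1}(\{1,\ldots,k\})=b_{k-1}-b_k .
\end{align*}
Summed over $1\leq k\leq\ell$, the right-hand sides total at most $a_\ell+b_0\leq2\log N$. We may therefore fix a $k$ for which the two left-hand sides add up to at most $2\varepsilon$.

On $W=V_{k-1}\oplus V_k$, with $\omega=\omega_k$, define
$$
\Gamma_w=\begin{pmatrix}0&B_k(w)^T\\B_k(w)&0\end{pmatrix},\qquad
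\sigma_\omega=\frac12\begin{pmatrix}\rho^{k-1}_{\{k\}}&0\\0&\rho^k_{\{k\}}\end{pmatrix}.
$$
Then $\chi(\sigma_\omega)$ is half the sum of the two left-hand sides, so it is at most $\varepsilon$. The other three requirements follow from (A) and \eqref{iso}.
\end{proof}

We next show that the operators of an $\varepsilon$-system nearly anticommute. It matters that the error is of order $\varepsilon$ rather than $\sqrt\varepsilon$. Given an $\varepsilon$-system, write
$$
S=\sigma^{1/2},\qquad S_\omega=\sigma_\omega^{1/2},\qquad R_\omega=\Gamma_\omega S_\omega,\qquad d_\omega=\|S_\omega-S\|_2,
$$
and
$$
\theta=36\varepsilon+16/m .
$$
Then $S_\omega$ commutes with $\Gamma_\omega$, and $\Gamma_\omega^2S_\omega=S_\omega$. Hence $R_\omega$ is symmetric and $R_\omega^2=\sigma_\omega$. By (E4) we have $\EE\,d_\omega^2\leq\varepsilon$.

\begin{lemma}\label{anti}
Let $\omega$ and $\eta$ be independent and uniform on $\Omega$. In any $\varepsilon$-system,
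$$
\EE\,\tr(R_\omega\Gamma_\eta R_\omega\Gamma_\eta)\leq-1+\theta .
$$
\end{lemma}

\begin{proof}
Write $\{X,Y\}=XY+YX$. Since $0\preceq I-\Gamma_\omega^2\preceq I$ and $(I-\Gamma_\omega^2)S_\omega=0$, we have $\|(I-\Gamma_\omega^2)S\|_2\leq d_\omega$. For $i<j$ let $\xi_\pm=(\delta_i\pm\delta_j)/\sqrt2$. Then $\{\Gamma_{\delta_i},\Gamma_{\delta_j}\}=\Gamma_{\xi_+}^2-\Gamma_{\xi_-}^2$, and so
$$
\|\{\Gamma_{\delta_i},\Gamma_{\delta_j}\}S\|_2^2\leq2d_{\xi_+}^2+2d_{\xi_-}^2 .
$$
The average of the right-hand side over all pairs $i<j$ is at most $4\varepsilon$.

If $\omega$ and $\eta$ have disjoint supports, then $\{\Gamma_\omega,\Gamma_\eta\}$ is a sum of four terms $\pm\frac12\{\Gamma_{\delta_i},\Gamma_{\delta_j}\}$ with $i\neq j$. By symmetry all pairs $\{i,j\}$ are equally likely to occur. By the Cauchy--Schwarz inequality, the conditional expectation of $\|\{\Gamma_\omega,\Gamma_\eta\}S\|_2^2$ is then at most $16\varepsilon$. The supports meet with probability at most $4/m$, and the squared norm never exceeds $4$. Therefore
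\begin{equation}\label{ac}
\EE\,\|\{\Gamma_\omega,\Gamma_\eta\}S\|_2^2\leq16\varepsilon+16/m .
\end{equation}

Put $d=d_\omega+d_\eta$, so that $\|S_\omega-S_\eta\|_2\leq d$ and $\EE\,d^2\leq4\varepsilon$. As $S_\eta$ commutes with $\Gamma_\eta$,
$$
\{\Gamma_\eta,R_\omega\}-\{\Gamma_\omega,\Gamma_\eta\}S=\Gamma_\eta\Gamma_\omega(S_\omega-S)+\Gamma_\omega(S_\omega-S_\eta)\Gamma_\eta+\Gamma_\omega\Gamma_\eta(S_\eta-S),
$$
and the right-hand side has Frobenius norm at most $2d$. As $(I-\Gamma_\eta^2)^{1/2}S_\eta=0$, we also have
$$
1-\|\Gamma_\eta R_\omega\|_2^2=\|(I-\Gamma_\eta^2)^{1/2}S_\omega\|_2^2\leq d^2 .
$$
Consequently
\begin{align*}
1+\tr(R_\omega\Gamma_\eta R_\omega\Gamma_\eta)&=1-\|\Gamma_\eta R_\omega\|_2^2+\tfrac12\|\{\Gamma_\eta,R_\omega\}\|_2^2\\
&\leq5d^2+\|\{\Gamma_\omega,\Gamma_\eta\}S\|_2^2 .
\end{align*}
Take expectations and use \eqref{ac}.
\end{proof}

\begin{lemma}\label{clifford}
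If there is an $\varepsilon$-system on $W$, and $\dim W\geq2$, then
$$
\log\dim W\geq\frac1{20\theta}.
$$
\end{lemma}

\begin{proof}
This is clear if $\theta>1/4$, so assume that $\theta\leq1/4$. Then $\varepsilon\leq1/144$, and $T=\lfloor1/(4\theta)\rfloor$ satisfies $T\geq1/(8\theta)$. The range of $\sigma_\omega$ is invariant under $\Gamma_\omega$ and lies in the range of $\sigma$. Compressing all operators to the range of $\sigma$ thus gives another $\varepsilon$-system, and we may assume that $S$ is invertible. We shall construct states $\Xi_0,\ldots,\Xi_T$ on $W\otimes W$ whose entropy grows by at least $4/5$ at each step.

\emph{A reversible map.} Let $K_\omega=R_\omega S^{-1}$. Then
\begin{equation}\label{kraus}
\EE\,K_\omega^TK_\omega=I,\qquad K_\omega\sigma K_\omega^T=\sigma_\omega .
\end{equation}
On the symmetric operators on $W$ consider the map $\Phi(X)=\EE\,K_\omega^TXK_\omega$ and the inner product $(X,Y)=\tr(SXSY)$. Since
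$$
(\Phi(X),Y)=\EE\,\tr(R_\omega XR_\omega Y),
$$
the map $\Phi$ is self-adjoint. It preserves the semidefinite order and fixes $I$, so its eigenvalues $\lambda_i$ lie in $[-1,1]$. Hence there are numbers $p_i\geq0$ such that
$$
c_t:=\EE\,(\Phi^t(\Gamma_\eta),\Gamma_\eta)=\sum_ip_i\lambda_i^t,\qquad t=0,1,2,\ldots.
$$
We have $c_0\leq1$ by the Cauchy--Schwarz inequality, and $c_1\leq-1+\theta$ by Lemma \ref{anti}. Also $(-\lambda)^t\geq1-t(1+\lambda)$ on $[-1,1]$. It follows that for $t\geq1$,
$$
(-1)^tc_t\geq(1-t)c_0-tc_1\geq1-t\theta,
$$
while $c_0\geq-c_1\geq1-\theta$. Thus $(-1)^tc_t\geq3/4$ for $0\leq t\leq T$, and
\begin{equation}\label{gap}
|c_t-c_{t+1}|\geq3/2\qquad(0\leq t<T).
\end{equation}

\emph{The states.} In an orthonormal basis $(f_a)$ of $W$, let $z=\sum_{a,b}S_{ab}\,f_a\otimes f_b$. This is a unit vector, and $z^T(X\otimes Y)z=(X,Y)$ for symmetric $X$ and $Y$. Define
$$
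\Xi_0=zz^T,\qquad\Xi_{t,\omega}=(K_\omega\otimes I)\,\Xi_t\,(K_\omega\otimes I)^T,\qquad\Xi_{t+1}=\EE\,\Xi_{t,\omega}.
$$
Let $\tr_2$ be the partial trace over the second factor. By \eqref{kraus} and induction,
$$
\tr_2\Xi_t=\sigma,\qquad\tr_2\Xi_{t,\omega}=\sigma_\omega,\qquad\tr\bigl(\Xi_t(X\otimes Y)\bigr)=(\Phi^t(X),Y).
$$
In particular $\Xi_t$ and $\Xi_{t,\omega}$ are states. The operators $O_\omega=\Gamma_\omega\otimes\Gamma_\omega$ satisfy $\|O_\omega\|\leq1$ and $\EE\,\tr(\Xi_tO_\omega)=c_t$.

\emph{Passing from $\Xi_t$ to $\Xi_{t,\omega}$ loses little entropy.} Let $\pi=I/\dim W$. Every state $\Xi$ on $W\otimes W$ satisfies
$$
D\bigl(\Xi\,\|\,(\tr_2\Xi)\otimes\pi\bigr)=H(\tr_2\Xi)-H(\Xi)+\log\dim W .
$$
By \eqref{kraus} we may apply (E2) to the states $\Xi_t$ and $\sigma\otimes\pi$, and to the map
$$
X\mapsto\bigoplus_{\omega\in\Omega}|\Omega|^{-1}(K_\omega\otimes I)X(K_\omega\otimes I)^T .
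$$
This gives $\EE\,[H(\sigma_\omega)-H(\Xi_{t,\omega})]\leq H(\sigma)-H(\Xi_t)$, and so
\begin{equation}\label{loss}
\EE\,H(\Xi_{t,\omega})\geq H(\Xi_t)-\varepsilon .
\end{equation}

\emph{Averaging over $\omega$ gains entropy.} Fix $\omega$, and put $M=S_\omega S^{-1}$, $Z=\Xi_t^{1/2}$ and $Z'=(M\otimes I)Z$. Since $K_\omega=\Gamma_\omega M$ and $\Gamma_\omega^2M=M$, we have $K_\omega^T\Gamma_\omega K_\omega=M^T\Gamma_\omega M$. Hence
$$
\tr(\Xi_{t,\omega}O_\omega)=\tr(Z'^TO_\omega Z'),\qquad\tr(\Xi_tO_\omega)=\tr(Z^TO_\omega Z).
$$
From $\tr_2\Xi_t=S^2$ we get $\|Z\|_2=\|Z'\|_2=1$ and $\|Z'-Z\|_2=\|(M-I)S\|_2=d_\omega$. The two traces therefore differ by at most $2d_\omega$. Averaging over $\omega$ and using \eqref{gap}, we find for $0\leq t<T$ that
\begin{align*}
\EE\,\|\Xi_{t,\omega}-\Xi_{t+1}\|_1&\geq\bigl|\EE\,\tr(\Xi_{t,\omega}O_\omega)-c_{t+1}\bigr|\\
&\geq|c_t-c_{t+1}|-2\sqrt\varepsilon\geq4/3 .
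\end{align*}
By \eqref{chi} and (E3), $H(\Xi_{t+1})-\EE\,H(\Xi_{t,\omega})\geq8/9$. Together with \eqref{loss} this yields
$$
H(\Xi_{t+1})-H(\Xi_t)\geq\frac89-\frac1{144}>\frac45 .
$$
Thus $2\log\dim W\geq H(\Xi_T)\geq4T/5\geq1/(10\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Spectrahedrality and the upper bounds follow from Lemma \ref{normal} and Examples \ref{words} and \ref{exterior}.

Let $\nu=\log\size(C_{m,\ell})$. By Lemmas \ref{normal} and \ref{quiet} there is a $(\nu/\ell)$-system on a space $W$ with $\log2\leq\log\dim W\leq\nu$. Lemma \ref{clifford} then gives
$$
\frac{720\,\nu^2}{\ell}+\frac{320\,\nu}{m}\geq1 .
$$
If $\nu\leq\min\{m,\sqrt\ell\}/400$, the left-hand side would be at most $720/400^2+4/5<1$. Hence $\nu>\min\{m,\sqrt\ell\}/400$.
\end{proof}

\end{document}
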